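\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand\D{\mathcal{D}}
\newcommand\mo{\mathcal{O}}
\newcommand\ml{\mathcal{L}}
\newcommand\mm{\mathcal{M}}
\newcommand\mpp{\mathcal{P}}
\newcommand\ma{\mathcal{A}}
\newcommand\mb{\mathcal{B}}
\newcommand\mc{\mathcal{C}}
\newcommand\muu{\mathcal{U}}
\newcommand\mq{\mathcal{Q}}
\newcommand\mn{\mathcal{N}}
\newcommand\mx{\mathcal{X}}
\newcommand\tensor{\otimes}
\newcommand\home{\operatorname{Hom}}
\newcommand\ext{\operatorname{Ext}}
\newcommand\End{\operatorname{End}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\SL{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}

\begin{document}
\title[Strange duality for planar curves]{Strange duality for curves with planar singularities}
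\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Belkale proved the strange duality conjecture for generic curves, and
Marian and Oprea proved a stronger, symmetric form of it for all
smooth complex curves. We prove the symmetric form, together with the
Verlinde formula, for every integral projective curve of positive
genus with planar singularities, in all ranks, degrees and
characteristics. We also show that among smoothable integral curves
the planarity hypothesis is necessary.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be an integral projective curve of arithmetic genus $g\geq 1$
over an algebraically closed field $\Bbbk$. The degree of a coherent
sheaf $G$ of rank $k$ is defined by $\chi(G)=\deg G+k(1-g)$. For a
flat family $G$ of coherent sheaves on $X$, let
$\D(G)=\det R\Gamma(X,G)^{-1}$. If $\chi(G)=0$, this line bundle has a
canonical section $\sigma(G)$, which vanishes exactly where
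$H^0(X,G)\neq 0$.

Suppose for a moment that $X$ is smooth and $\Bbbk=\mathbb{C}$. A
vector bundle $F$ of rank $k$ and degree $k(g-1)$ gives a section
$\Theta_F:E\mapsto\sigma(E\tensor F)$ of the $k$th power of the
determinant bundle on $SU_X(r)$. Strange duality says that the
$\Theta_F$ span the space of all sections. The following is known.
\begin{itemize}
\item It holds for $k=1$ \cite{BNR}.
\item It holds for generic $X$, by Belkale \cite{B1}.
\item It holds for every smooth complex $X$, and in arbitrary degree,
by Marian and Oprea \cite{MO}. See also \cite{B2}.
\item It has versions for parabolic bundles \cite{Ou} and for
conformal blocks \cite{Pa}.
\end{itemize}
Non-abelian theta functions on singular curves are studied in
\cite{NR,Su,Ka,BG}. In all of these works the singularities are nodes.

Marian and Oprea deduce strange duality from a symmetric statement in
which the determinants vary on both sides. This is the statement that
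we extend. Call $X$ {\em planar} if its Zariski tangent spaces have
dimension at most two. Every integral curve on a smooth surface is
planar, whatever the multiplicities of its points.

For planar $X$, let $\muu(r,d)$ be the stack of torsion free sheaves
$E$ of rank $r$ and degree $d$ which are locally of the form
$\mo^{r-1}\oplus I$. It contains all vector bundles, and its
complement in the stack of torsion free sheaves has codimension at
least two (Proposition~\ref{count}). For $r=1$ it is the whole
compactified Jacobian, viewed as a stack. Each $E\in\muu(r,d)$ has a
determinant $\det E=\bigwedge^rE/\text{torsion}$.

Fix integers $r,k\geq 1$ and $d,e$ with $kd+re=rk(g-1)$, and a line
bundle $M$ of degree $g-1+d-e$. For $E\in\muu(r,d)$ and
$F\in\muu(k,e)$, at least one of them locally free, put
\begin{equation}\label{kernel}
\begin{aligned}
\mpp(E,F)&=\D(E\tensor F)\tensor\D((\det E)^*\tensor\det F\tensor M),\\
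\kappa(E,F)&=\sigma(E\tensor F)\tensor\sigma((\det E)^*\tensor\det F\tensor M).
\end{aligned}
\end{equation}
Choose vector bundles $E_0\in\muu(r,d)$ and $F_0\in\muu(k,e)$, and let
$\ml=\mpp(\cdot,F_0)$ and $\mm=\mpp(E_0,\cdot)$. Then
$\mpp\cong\ml\boxtimes\mm$ (Proposition~\ref{box}). So $\kappa$
defines, up to scalars, a map
\begin{equation}\tag{$\dagger$}
H^0(\muu(k,e),\mm)^*\to H^0(\muu(r,d),\ml).
\end{equation}
For smooth complex curves this is the symmetric duality map of
\cite{MO}.

\begin{theorem}\label{main}
Let $X$ be planar and $\Bbbk$ of any characteristic.
\begin{enumerate}
\item The sections $\kappa(\cdot,F)$, for $F$ a vector bundle, span
$H^0(\muu(r,d),\ml)$. The sections $\kappa(E,\cdot)$, for $E$ a vector
bundle, span $H^0(\muu(k,e),\mm)$. The map $(\dagger)$ is an
isomorphism.
\item The dimension $v$ of these spaces is the same as for a smooth
complex curve of genus $g$. In particular, for $d=0$ and $n=r+k$,
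\begin{equation}\tag{$\ddagger$}
v=\sum_{\substack{A\subset\{1,\dots,n\}\\ |A|=r}}\
\prod_{a\in A,\ b\notin A}\Bigl|2\sin\frac{\pi(a-b)}{n}\Bigr|^{g-1}.
\end{equation}
\end{enumerate}
\end{theorem}

Call $X$ {\em smoothable} if it is the closed fiber of a flat
projective family over a complete discrete valuation ring with smooth
generic fiber. Planar curves are smoothable. For any smoothable $X$,
$\mpp$ is still a box product on pairs of vector bundles, so one can
ask whether the sections $\kappa(\cdot,F)$ span a space of dimension
$v$. This happens for all $r$ and $k$ only in the planar case:

\begin{theorem}\label{sharp}
Suppose that $X$ is smoothable and not planar. Then for $r=1$, $d=0$
and all large $k$, the sections $\kappa(\cdot,F)$, for $F$ a vector
bundle, span a space of dimension less than $v=(k+1)^g$.
\end{theorem}

The spanning theorem of \cite{B1} is recovered from Theorem~\ref{main}
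by restriction to bundles with trivial determinant
(Section~\ref{examples}). For singular $X$, restriction shows that the
$\Theta_F$ span every section on the stack of $\SL_r$-bundles which
extends to $\muu(r,0)$. We do not claim that all sections extend. We
also do not treat reducible or nonreduced curves.

\subsection{The main idea}
The proofs in \cite{B1} and \cite{MO} have two parts. An enumerative
problem, counting subbundles $S_i$ of a bundle $V$ of rank $r+k$,
produces linearly independent theta functions, because
$\home(S_i,V/S_j)$ vanishes only for $i=j$. The Verlinde formula then
shows that there are no others. We keep the first part, which is
Belkale's idea, in the form given to it by Marian and Oprea. For the
second part no dimension formula is available in advance.

Instead we prove an interpolation formula. Given sections $s$ of $\ml$
and $t$ of $\mm$, we sum $st/\kappa$ over the solutions of the
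enumerative problem. Up to a factor depending on $\det V$, the
denominator is the Jacobian determinant of the problem. As in the
classical theorems of Abel and Euler--Jacobi on traces, the sum
therefore has no poles as $V$ varies with fixed determinant, and so it
is constant. Comparing its values at two bundles $V$ expresses an
arbitrary section in terms of theta functions.

Poles are detected in codimension one, so only the mildest non locally
free sheaves enter the argument. Planarity is what makes all the other
sheaves occur in codimension at least two.

\section{Torsion free sheaves on planar curves}\label{sheaves}
Until Section~\ref{converse}, $X$ is planar. Let $\mb(k,e)$ and
$\mc(k,e)$ be the stacks of vector bundles and of all coherent sheaves
of rank $k$ and degree $e$. Thus
$\mb(k,e)\subset\muu(k,e)\subset\mc(k,e)$. The stack $\mb(k,e)$ is
smooth and irreducible of dimension $k^2(g-1)$ (Lemma~\ref{serre}).

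A {\em planar family} is a flat projective morphism $\mx\to T$, with
$T$ regular, integral and noetherian, whose geometric fibers are
integral planar curves of genus $g$ and whose generic fiber is smooth.
The corresponding relative stacks carry a subscript $T$. By
Lemma~\ref{smoothing}, $X$ is a fiber of a planar family to which
$E_0$, $F_0$ and $M$ extend.

\subsection{The determinant morphism}
Planar curves are Gorenstein, so $\mathcal{E}xt^i(F,\mo)=0$ for $i>0$
and $F$ torsion free. Hence the dual of a flat family of torsion free
sheaves is flat and commutes with base change \cite[(1.10)]{AK}.

Suppose that one member of such a family $F$ has a summand $\mo^{k-1}$
near a point. The inclusion and the projection of this summand both
lift to the family. So $F\cong\mo^{k-1}\oplus I$ near that point, with
$I$ a flat family of rank one torsion free sheaves. In particular
$\muu_T(k,e)$ is open in $\mc_T(k,e)$. Let $j$ be the inclusion of the
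relative smooth locus, and define $\det F$ to be the image of
$\bigwedge^kF\to j_*j^*\bigwedge^kF$. Locally it is isomorphic to $I$,
so it is flat and commutes with base change.

\begin{proposition}\label{detsmooth}
The morphism $\det:\muu_T(k,e)\to\muu_T(1,e)$ is smooth. The stack
$\muu_T(k,e)$ is flat over $T$, with integral Gorenstein fibers. Every
regular function on $\muu(k,e)$ is constant.
\end{proposition}
\begin{proof}
Let $F$ be a family over an Artin local ring, and suppose given a
lifting of $\det F$ over a square zero extension. Cover the curve by
two affine open sets, the first containing the singular points and the
second containing none, on each of which
$F\cong\mo^{k-1}\oplus\det F$ compatibly with determinants. The gluing
map is a section of the smooth group scheme
$\SL(\mo^{k-1}\oplus\det F)$ over an affine scheme. It lifts, and so
$\det$ is smooth.

The relative compactified Jacobian of a family of integral planar
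curves is flat, and its geometric fibers are integral local complete
intersections \cite[Theorem 9]{AIK}. The stack $\muu_T(1,e)$ is a
$\mathbb{G}_m$-gerbe over it. So $\muu_T(k,e)$ is flat, with reduced
Gorenstein fibers in which the vector bundles are dense. The fibers
are therefore irreducible.

A regular function on $\muu(k,e)$ is constant on bundles with a given
determinant (Lemma~\ref{serre}). It is also constant on the sheaves
$\mo^{k-1}\oplus I$, since the compactified Jacobian is a projective
variety. Hence it is constant.
\end{proof}

We will use the following extension principle twice.
\begin{lemma}\label{hartogs}
Let $\mathcal{Y}$ be flat over $T$ with Gorenstein fibers. Let
$\mathcal{Y}'$ be an open substack which contains the generic fiber and
is dense in every fiber. Then sections of line bundles on
$\mathcal{Y}$, and isomorphisms between such line bundles, extend
uniquely from $\mathcal{Y}'$ to $\mathcal{Y}$.
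\end{lemma}
\begin{proof}
$\mathcal{Y}$ is Cohen--Macaulay, and $\mathcal{Y}-\mathcal{Y}'$ has
codimension at least two.
\end{proof}

\subsection{A dimension count}
That planarity controls the boundary in higher rank goes back to Rego
\cite{Re}. We need an estimate in codimension two which also covers
sheaves with torsion. The count of commuting matrices in the proof is
standard; compare \cite{Ba}.

\begin{proposition}\label{count}
Put $\delta=k^2(g-1)$. The sheaves in $\mc(k,e)$ which are not locally
free form a locus of dimension at most $\delta-1$. Outside a locus of
dimension at most $\delta-2$, every $F\in\mc(k,e)$ is of one of the
following types.
\begin{enumerate}
\item[(i)] $F$ is locally $\mo^{k-1}\oplus I$, with $I$ torsion free
and generated by at most two elements.
\item[(ii)] $k=1$ and $F=N\oplus\mo_p$, with $N$ a line bundle and $p$
a smooth point.
\end{enumerate}
\end{proposition}
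\begin{proof}
Near a given point of $\mc(k,e)$, choose a very negative vector bundle
$G$ of rank $k$, and consider the stack $\mathcal{Z}$ of exact
sequences
$$0\to G\to F\to Z\to 0,$$
where $Z$ has finite length $\ell$. Over the open set where
$H^1(G^*\tensor F)=0$, the stack $\mathcal{Z}$ is open in a vector
bundle of rank $\chi(G^*\tensor F)=k\ell-\delta$. Its image contains
the given point. So to bound a locus in $\mc(k,e)$ by $\delta-c$, it
suffices to bound its inverse image in $\mathcal{Z}$ by $k\ell-c$.

The fiber of $\mathcal{Z}$ over $Z$ is the vector space $\ext^1(Z,G)$.
It has dimension $k\ell$, because $Z\mapsto Z'=\mathcal{E}xt^1(Z,\mo)$
is Matlis duality. Decompose $Z$ according to its support. Finite
length sheaves on the smooth locus form a stack of dimension $0$.

A nonzero finite length sheaf supported at a singular point is given
by commuting nilpotent matrices $x,y$, up to conjugation. Suppose that
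$x$ has $b$ Jordan blocks. The centralizer algebra of $x$, modulo its
radical, is a product of matrix algebras whose sizes add up to $b$. So
its nilpotent elements have codimension $b$, and the sheaves with this
Jordan type form a stack of dimension at most $-b$. Therefore
$\dim\mc(k,e)=\delta$, and the sheaves which are not locally free at
some singular point have dimension at most $\delta-1$.

Discarding a locus of dimension $k\ell-2$ in $\mathcal{Z}$, we may
assume that $b=1$ at any singular point $p$ in the support of $Z$.
Then $Z_p$ and $Z'_p$ are cyclic. The extension class at $p$ lies in
$(Z_p')^k$. Discarding another such locus, we may assume that one of
its coordinates generates $Z'_p$. After a change of basis in $G_p$ the
other coordinates vanish. So $F_p=\mo^{k-1}\oplus I$, where $I$ is an
extension of $Z_p$ by $\mo$ whose class generates $Z_p'$. This class
has nonzero restriction to each nonzero submodule of $Z_p$, so $I$ is
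torsion free. It is generated by two elements.

Finally, the torsion of $F$ on the smooth locus splits off, say
$F=F_1\oplus R$ with $R$ of length $a$. The group $\home(F_1,R)$
contributes $ka$ further automorphisms. So these $F$ form a locus
whose dimension is $ka$ less than that of the corresponding $F_1$.
Applying the bounds above to $F_1$ finishes the proof.
\end{proof}

\section{Determinant of cohomology and frames}
\subsection{The kernel}
Let $\mx\to T$ be a planar family carrying $E_0$, $F_0$ and $M$.
Shrink $T$ so that $\mpp(E_0,F_0)$ is trivial. Equation~\eqref{kernel}
defines $\mpp$ and $\kappa$ on the open substack
$\mathcal{W}_T\subset\muu_T(r,d)\times_T\muu_T(k,e)$ where $E$ or $F$
is locally free.

\begin{proposition}\label{box}
There is an isomorphism $\mpp\cong\ml\boxtimes\mm$ on $\mathcal{W}_T$,
and $\kappa$ extends to a section of $\ml\boxtimes\mm$ on
$\muu_T(r,d)\times_T\muu_T(k,e)$. On each geometric fiber the
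isomorphism is unique up to a scalar.
\end{proposition}
\begin{proof}
For virtual bundles $u,w$ of rank zero on a family of smooth curves,
Deligne \cite[\S 7]{De} constructs a functorial isomorphism between
$\det R\Gamma(u\tensor w)$ and the bimultiplicative pairing
$\langle\det u,\det w\rangle$. Put $a=\det E\tensor(\det E_0)^{-1}$
and $b=\det F\tensor(\det F_0)^{-1}$. Over the generic point of $T$ we
obtain
$$\mpp\tensor(\ml\boxtimes\mm)^{-1}\cong
\langle a,b\rangle^{-1}\tensor\langle a^{-1},b\rangle^{-1}\cong\mo.$$
Normalize this trivialization so that it is a unit along the section
$(E_0,F_0)$. The stack $\mb_T(r,d)\times_T\mb_T(k,e)$ is smooth over
$T$ with irreducible fibers. So the divisor of the trivialization on
this stack is pulled back from $T$, and it is zero by the
normalization.

Lemma~\ref{hartogs} extends the isomorphism to $\mathcal{W}_T$, and
$\kappa$ to the whole product. Uniqueness follows from the last
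assertion of Proposition~\ref{detsmooth}.
\end{proof}

The first paragraph of this proof does not use planarity. It gives the
box product decomposition on pairs of vector bundles which is implicit
in Theorem~\ref{sharp}.

\subsection{Frames}
The following is Belkale's notion of a frame \cite{B1}, adapted to the
kernel $\kappa$.
\begin{defi}
A frame of size $m$ is a tuple $(E_1,\dots,E_m;F_1,\dots,F_m)$ with
$E_i\in\mb(r,d)$ and $F_j\in\mb(k,e)$, such that the matrix
$(\kappa(E_i,F_j))$ is nonsingular.
\end{defi}
For a frame, the sections $\kappa(\cdot,F_j)$ are linearly
independent, and so are the sections $\kappa(E_i,\cdot)$.

\section{Outline of the argument}\label{outline}
\subsection{The enumerative problem}
Put $n=r+k$ and $\mn=\mb(n,e-d)$. Let $\mq$ be the stack of exact
sequences
$$0\to S\to V\to F\to 0,\qquad V\in\mn,\quad F\in\mc(k,e).$$
The morphism $\pi:\mq\to\mn$ is a relative Quot scheme, so it is
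projective. We always write $E=S^*$. Consider the open substacks
\begin{itemize}
\item $\mq^b$, where $F$ is locally free;
\item $\mq^0$, where $F\in\muu(k,e)$ and $S\in\muu(r,-d)$;
\item $\mq^1$, where $F$ is locally free at the singular points of $X$.
\end{itemize}

\begin{lemma}\label{quot}
The morphism $\mq_T\to\mc_T(k,e)$ is smooth. The stack
$\mq^0\cup\mq^1$ is integral of dimension $\dim\mn$, and its
complement in $\mq$ has dimension at most $\dim\mn-2$.
\end{lemma}
\begin{proof}
Suppose that $F$ has been lifted over a small extension of Artin
rings. The bundle $V$ lifts, and the obstruction to lifting $V\to F$
lies in $H^1(V^*\tensor F)$. The map $H^1(\End V)\to H^1(V^*\tensor F)$
is surjective, so the obstruction is removed by changing the lift of
$V$. This proves smoothness. The relative dimension is
$$\chi(V^*\tensor F)-\chi(\End V)=(n^2-k^2)(g-1).$$

If $F$ is of type (i) in Proposition~\ref{count}, then $S$ is locally
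the sum of $\mo^{r-1}$ and the kernel of a surjection $\mo^2\to I$. So
the sequence lies in $\mq^0$. If $F$ is of type (ii), it lies in
$\mq^1$. This gives the bound on the complement.

The stack $\mq^0$ is smooth over $\muu(k,e)$. If $F$ is locally free
at the singular points then $\ext^2(F,F)=0$, so $\mq^1$ is smooth of
dimension $\dim\mn$. Hence both are reduced and contain $\mq^b$ as a
dense open substack. Finally, $\mq^b$ is the stack of extensions of
$F$ by $S$. It is a vector bundle stack over
$\mb(r,d)\times\mb(k,e)$, and so it is irreducible.
\end{proof}

\begin{defi}
A bundle $V\in\mn$ is good if $H^0(\det V\tensor M)=0$ and if, at
every point of $\pi^{-1}(V)$, the sheaf $F$ is locally free and
$\home(S,F)=0$.
\end{defi}

\begin{proposition}\label{good}
Good bundles form a dense open substack of $\mn$, over which $\pi$ is
finite \'etale of some degree $m\geq 1$. The number $m$ is the same as
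for a smooth complex curve of genus $g$. The points $(S_i,F_i)$ over a
good bundle give a frame $(E_1,\dots,E_m;F_1,\dots,F_m)$ whose matrix
is diagonal.
\end{proposition}
\begin{proof}
On $\mq^b$ we have $\chi(S^*\tensor F)=0$. So $\pi$ is \'etale on the
open substack of $\mq^b$ where $\home(S,F)=0$. This substack is
nonempty by Lemma~\ref{orthogonal}. By Lemma~\ref{quot}, its
complement in $\mq$ has dimension less than $\dim\mn$. Since $\pi$ is
proper, and a general line bundle of degree $g-1$ has no sections, the
first assertion follows.

In a planar family, the good bundles form an open substack of the
irreducible stack $\mn_T$. It meets every fiber, and $\pi$ is finite
\'etale over it. So $m$ is constant in planar families. The second
assertion now follows from Lemma~\ref{smoothing} and the connectedness
of the moduli of smooth curves in characteristic zero.

We have $\kappa(E_i,F_i)=\sigma(S_i^*\tensor F_i)\,\sigma(\det V\tensor M)\neq0$.
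For $i\neq j$ the composite $S_i\to V\to F_j$ is nonzero, since $S_i$
and $S_j$ are distinct subsheaves of the same rank and degree. Hence
$\kappa(E_i,F_j)=0$.
\end{proof}

\subsection{The interpolation formula}
Let $s\in H^0(\muu(r,d),\ml)$ and $t\in H^0(\muu(k,e),\mm)$. For good
$V$ put
$$\Phi_{s,t}(V)=\sum_{i=1}^m\frac{s(E_i)\,t(F_i)}{\kappa(E_i,F_i)}\in\Bbbk.$$

\begin{proposition}\label{constant}
$\Phi_{s,t}(V)$ depends only on $s$, $t$ and $\det V$.
\end{proposition}
This will be proved in Section~\ref{traces}. We first deduce the main
theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a good bundle $V$, with frame $(E_i;F_i)$. Let $V'$ be a good
bundle with the same determinant, and let $(S,F)$ be a point of
$\pi^{-1}(V')$. Apply Proposition~\ref{constant} with
$s=\kappa(\cdot,F)$ and arbitrary $t$. The matrix of the frame of $V'$
is diagonal, so $\Phi_{s,t}(V')=t(F)$. Therefore
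\begin{equation}\label{lagrange}
t(F)=\sum_{i=1}^m\frac{t(F_i)}{\kappa(E_i,F_i)}\,\kappa(E_i,F).
\end{equation}
Taking $t=\kappa(E,\cdot)$ and arbitrary $s$ gives in the same way
\begin{equation}\label{lagrange2}
s(E)=\sum_{i=1}^m\frac{s(E_i)}{\kappa(E_i,F_i)}\,\kappa(E,F_i).
\end{equation}

By Lemma~\ref{serre}, the pairs of vector bundles $(S,F)$ with
$\det S\tensor\det F\cong\det V$ form an irreducible stack which maps
onto each factor. So do the extensions $V'$ of such $F$ by $S$. Those
with $V'$ good form an open substack, which is nonempty because $V$
occurs. Thus \eqref{lagrange} holds for a dense set of $F$, and
\eqref{lagrange2} for a dense set of $E$. The stacks $\muu(k,e)$ and
$\muu(r,d)$ are integral, so both are identities of sections.

Hence the $\kappa(\cdot,F_i)$ and the $\kappa(E_i,\cdot)$ are bases of
the two spaces. Moreover
$$\kappa=\sum_{i=1}^m\frac{\kappa(\cdot,F_i)\boxtimes\kappa(E_i,\cdot)}{\kappa(E_i,F_i)},$$
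so $(\dagger)$ is an isomorphism and $v=m$. By
Proposition~\ref{good}, $v$ may be computed on a smooth complex curve.
There, for $d=0$, the unstable bundles have codimension at least two.
So the sections of $\ml$ are those on the moduli space of semi-stable
bundles, and their dimension is $(\ddagger)$ by the Verlinde formula
(see \cite{MO}).
\end{proof}

\section{Proof of Proposition~\ref{constant}}\label{traces}
\subsection{Traces and the different}
We recall the following from \cite[Discriminants and Differents]{St}.
A flat, locally quasi-finite morphism $f$ of noetherian schemes has a
dualizing sheaf $\omega_f$ with a section $\tau_f$, such that:
\begin{enumerate}
\item $(\omega_f,\tau_f)$ commutes with base change and with
restriction to open subsets of the source.
\item If $f$ is finite, then $f_*\omega_f$ is the dual of $f_*\mo$,
and $\tau_f$ is the trace.
\item If the fibers are Gorenstein, then $\omega_f$ is invertible.
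\item If $f$ is a local complete intersection, the zero scheme of
$\tau_f$ is defined by the zeroth Fitting ideal of $\Omega_f$.
\end{enumerate}
By (1), this applies to representable morphisms of stacks.

Let $\ma=\D(\det V\tensor M)$, a line bundle on $\mn$ with canonical
section $\vartheta=\sigma(\det V\tensor M)$. Pull $\ml$ and $\mm$ back
to $\mq^0$ by means of $E$ and $F$. On $\mq^b$,
Proposition~\ref{box} gives
\begin{equation}\label{factor}
\ml\tensor\mm\tensor\pi^*\ma^{-1}\cong\D(S^*\tensor F),\qquad
\kappa=\sigma(S^*\tensor F)\cdot\pi^*\vartheta .
\end{equation}
The next lemma extends this description to sequences in which neither
$S$ nor $F$ is locally free. It is proved in a smoothing, where such
sequences have codimension at least two.

\begin{lemma}\label{canonical}
On the open substack of $\mq^0$ where $\pi$ is quasi-finite, $\pi$ is
flat and there is an isomorphism
$$\ml\tensor\mm\tensor\pi^*\ma^{-1}\cong\omega_\pi$$
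which takes $\sigma(S^*\tensor F)$ to $\tau_\pi$ at the points of
$\mq^b$.
\end{lemma}
\begin{proof}
Put $X$ in a planar family as in Lemma~\ref{smoothing}. Let
$\mathcal{Y}\subset\mq^0_T$ be the quasi-finite locus of $\pi$, and
let $\mathcal{Y}'=\mathcal{Y}\cap\mq^b_T$. By Lemma~\ref{quot} and
Proposition~\ref{detsmooth}, $\mathcal{Y}$ is flat over $T$ with
Gorenstein fibers. The stack $\mn_T$ is smooth over $T$ of the same
relative dimension. So $\pi$ is flat on $\mathcal{Y}$ with Gorenstein
fibers, and $\omega_\pi$ is invertible.

On $\mathcal{Y}'$, the source and target of $\pi$ are smooth over $T$,
so (4) applies. Represent $R\home(S,F)$ locally on $\mathcal{Y}'$ by a
square matrix $A$. By the deformation theory of Quot schemes, the
relative derivations with values in a module $H$ are
$\home(S,F\tensor H)=\ker(A\tensor H)$. So $\Omega_\pi$ is the
cokernel of the transpose of $A$. Its Fitting ideal is generated by
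$\det A=\sigma(S^*\tensor F)$, which is nonzero by
Proposition~\ref{good}.

Thus $\tau_\pi$ and $\sigma(S^*\tensor F)$ define the same Cartier
divisor on $\mathcal{Y}'$. By \eqref{factor}, this gives the required
isomorphism on $\mathcal{Y}'$. It extends to $\mathcal{Y}$ by
Lemma~\ref{hartogs}. Now restrict to the closed fiber, using (1).
\end{proof}

\subsection{Regularity in codimension one}
We claim that $\Phi_{s,t}\cdot\vartheta$ extends to a regular section
of $\ma$ on $\mn$. Take a smooth chart $U\to\mn$, with $U$ a variety
on which $\ma$ has a generator $\alpha$, and pull $\mq$ back to $U$.
Consider the rational function
$$\phi=\frac{st}{\kappa}\cdot\pi^*\Bigl(\frac{\vartheta}{\alpha}\Bigr)$$
on $\mq^0\cup\mq^1$. Its trace under $\pi$ is
$\Phi_{s,t}\vartheta/\alpha$. Since $U$ is smooth, it suffices to show
that $\Tr(\phi)$ is regular at each point $\eta\in U$ of codimension
one.

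Let $\xi$ be a point over $\eta$. Its closure has dimension at least
$\dim U-1$. So $\xi$ lies in $\mq^0\cup\mq^1$, by Lemma~\ref{quot}. It
is not a generic point, because $\pi$ is generically \'etale. Hence
$\xi$ has codimension one. As this holds for every such $\xi$, the
fiber over $\eta$ is finite. So $\pi$ is finite over the discrete
valuation ring $\mo_{U,\eta}$. It is also flat there, since the source
is reduced and its components dominate $U$. By (2), it is now enough
to check that $\phi\tau_\pi$ is a regular section of $\omega_\pi$ at
each $\xi$: its value on the function $1$ is $\Tr(\phi)$.

If $\xi\in\mq^0$, then by \eqref{factor} $\phi\tau_\pi$ is the image of
the regular section $st/\pi^*\alpha$ under the isomorphism of
Lemma~\ref{canonical}.

Otherwise $k=1$, and $\xi$ is a generic point of the divisor on which
$F=N\oplus\mo_p$ is of type (ii). On $\mq^1$ the sheaf $S$ is locally
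free, so we have a morphism
$$(S^*,\ \det V\tensor(\det S)^{-1}):\mq^1\to\mb(r,d)\times\mb(1,e).$$
The function $st/\kappa$ is pulled back from the target. The divisor
in question is open in the vector bundle stack of extensions of
$N\oplus\mo_p$ by $S$, over the irreducible stack of triples
$(S,N,p)$. So it is irreducible and dominates the target. Hence $\phi$
itself is regular at $\xi$. This proves the claim.

It follows that $\Phi_{s,t}$ extends to a regular function on the open
substack $\vartheta\neq0$ of $\mn$. This substack is a union of fibers
of $\det$, and a regular function on such a fiber is constant
(Lemma~\ref{serre}). This proves Proposition~\ref{constant}.\qed

\subsection{Consequences and examples}\label{examples}
The two spaces in Theorem~\ref{main} also behave well in families.

\begin{corollary}
In the setting of Proposition~\ref{box}, the direct images of $\ml$
and $\mm$ on $T$ are vector bundles of rank $v$. Their fibers are the
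spaces in Theorem~\ref{main}, and $\kappa$ makes them dual to each
other.
\end{corollary}
\begin{proof}
\'Etale locally on $T$ there is a good bundle whose $v$ quotients are
defined over $T$. For local sections $s$ and $t$ of the direct images,
\eqref{lagrange} and \eqref{lagrange2} hold on every geometric fiber.
The total spaces are reduced, so these identities hold over $T$. Thus
the $\kappa(\cdot,F_i)$ and the $\kappa(E_i,\cdot)$ are bases of the
direct images, and they restrict to bases on every fiber.
\end{proof}

Next let $d=0$, $E_0=\mo^r$ and $F_0=N^{\oplus k}$, with $N$ a line
bundle of degree $g-1$. On the stack of $\SL_r$-bundles, $\ml$
restricts to the $k$th power of the determinant bundle, and
$\kappa(\cdot,F)$ restricts to a multiple of $\Theta_F$. So every
section which extends to $\muu(r,0)$ is a linear combination of
$\Theta_{F_1},\dots,\Theta_{F_v}$. On a smooth complex curve, for a
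suitable $M$, all sections extend \cite{MO}. The $F_i$ are then
semi-stable because $H^0(E_i\tensor F_i)=0$, and we recover the main
theorem of \cite{B1}.

Finally, take $k=1$ and $M=\mo$ in this example. Then $\mm$ is the
$n$th power of the theta bundle on the compactified Jacobian of degree
$g-1$, and
$$\kappa(E,F)=\sigma\bigl((E\oplus(\det E)^{-1})\tensor F\bigr).$$
So on every planar curve the space of theta functions of order $n$ has
dimension $n^g$, and it is spanned by the theta functions of
$\SL_n$-bundles. For smooth complex curves this is due to Beauville,
Narasimhan and Ramanan \cite{BNR}.

\section{Proof of Theorem~\ref{sharp}}\label{converse}
Now let $X$ be any smoothable integral curve, with smoothing
$\mx\to T=\operatorname{Spec}\Lambda$. The surface $\mx$ is
Cohen--Macaulay and regular outside finitely many closed points, so it
is normal. The relative compactified Jacobian $\bar J_T$ of degree
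zero is projective over $T$ \cite{AK}. Let $\bar J$ be its closed
fiber, $J\subset\bar J$ the open set of line bundles, and $J_0$ the
closure of $J$. Let $J_{\lim}$ be the closed fiber of the closure of
the generic fiber. It has pure dimension $g$, and it contains $J_0$
because line bundles lift.

\subsection{The limit of the Jacobians}
\begin{proposition}\label{limit}
If $J_{\lim}$ is irreducible, then $X$ is planar.
\end{proposition}
\begin{proof}
Let $\omega$ be the relative dualizing sheaf of $\mx$. Let $H_j$ be the
closure of the generic fiber in the relative Quot scheme of length $j$
quotients of $\omega$. For large $j$ this Quot scheme is a projective
bundle over a translate of $\bar J_T$ \cite[(8.4)]{AK}. So the closed
fiber of $H_j$ is then irreducible of dimension $j$. It follows that
for every $j\geq1$:
\begin{quote}
$(*)$ the quotients in the closed fiber of $H_j$ whose support contains
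a singular point form a set of dimension less than $j$.
\end{quote}
Indeed, this is clear for large $j$. If it failed for some $j$, then
by adding a general smooth point it would fail for $j+1$.

Take $j=1$. Then $H_1\subset\mathbb{P}(\omega)$ is birational to
$\mx$, and it is finite over $\mx$ by $(*)$. So $H_1=\mx$, and
$\omega$ has an invertible quotient. Since $\omega$ is torsion free of
rank one, it is invertible. We may therefore identify the Quot schemes
with Hilbert schemes.

Take $j=2$, and let $p$ be a singular point. Let $I_\Delta$ be the
ideal of the diagonal in $\mx\times_T\mx$. Its blow-up maps to $H_2$.
The fiber of the blow-up over $(p,p)$ is a closed set of tangent
directions to $X$ at $p$, which injects into $H_2$. By $(*)$ it has
dimension at most one. So two general functions $x,y$ on $\mx$
vanishing at $p$ have no common zero on it. Hence $x\tensor1-1\tensor x$
and $y\tensor1-1\tensor y$ generate the exceptional ideal over a
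neighborhood of $(p,p)$. Since $I_\Delta$ is invertible on a punctured
neighborhood of $(p,p)$, they generate $I_\Delta$ there.

Let $R$ be the complete local ring of $\mx$ at $p$. It is a normal
domain of dimension two, finite over $P=\Lambda[[x,y]]$. We have shown
that $R\tensor_PR\to R$ is an isomorphism away from the closed point.
So $P\to R$ is surjective away from the closed point. Its image is
thus a two dimensional hypersurface ring which is regular in
codimension one. Such a ring is normal, so it equals $R$. Therefore the
complete local ring of $X$ at $p$ is a quotient of $\Bbbk[[x,y]]$.
\end{proof}

\subsection{The estimate}
Suppose that $X$ is not planar. Fix a line bundle $N$ of relative
degree $g-1$ on $\mx$, and let $\Theta=\D(I\tensor N)$, where $I$ is
the universal sheaf over $\bar J_T$. This line bundle is ample on
$\bar J$ \cite{So}. It has degree $g!$ on the generic fiber, and hence
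on $J_{\lim}$. By Proposition~\ref{limit}, $J_{\lim}$ has a component
other than $J_0$. Therefore
\begin{equation}\label{volume}
(\Theta^g\cdot J_0)<g!.
\end{equation}

Let $Y$ be the normalization of the closure of $J$ in
$\bar J\times\bar J$, embedded by $L\mapsto(L,L^{-1})$. Let $I$ and
$I'$ be the two universal sheaves on $X\times Y$. Take $r=1$, $d=0$
and $F_0=N^{\oplus k}$. The line bundle $\mpp$ and its section
$\kappa$ extend to $Y\times\mb(k,e)$ by the formula
$\D(I\tensor F)\tensor\D(I'\tensor\det F\tensor M)$. In particular
$\ml$ extends to
$$\ml=\Theta^k\tensor\D(I'\tensor N'),\qquad N'=N^{\tensor k}\tensor M.$$

Multiply the isomorphism $\mpp\cong\ml\boxtimes\mm$ on
$J\times\mb(k,e)$ by a unit on $J$, so that it becomes the identity on
$J\times\{F_0\}$. This does not change the dimension of the span of
the $\kappa(\cdot,F)$. The divisor of the isomorphism on
$Y\times\mb(k,e)$ is pulled back from $Y$, and restriction to
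$Y\times\{F_0\}$ shows that it is zero. So every $\kappa(\cdot,F)$
lies in $H^0(Y,\ml)$.

The line bundles $N'$ have degree $g-1$. So the $\D(I'\tensor N')$
form a bounded family, and they all embed in a single line bundle $H$
on $Y$, independent of $k$. The direct image of $H$ on $J_0$ has rank
one. Hence
$$h^0(Y,\ml)\leq h^0(Y,\Theta^k\tensor H)
=\frac{(\Theta^g\cdot J_0)}{g!}\,k^g+O(k^{g-1}).$$
By \eqref{volume}, this is less than $(k+1)^g$ for large $k$.\qed

\appendix
\section{Some results on curves and vector bundles}
\begin{lemma}\label{serre}
On any integral projective curve, $\mb(k,e)$ is smooth and irreducible.
The determinant morphism is smooth with irreducible fibers, and every
regular function on such a fiber is constant.
\end{lemma}
\begin{proof}
Smoothness follows from the vanishing of $H^2$ on a curve. A globally
generated bundle of rank at least two on a curve has a nowhere
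vanishing section. So, for a sufficiently ample line bundle $H$, any
two given bundles are both extensions
$$0\to(H^{-1})^{\oplus(k-1)}\to F\to\det F\tensor H^{k-1}\to0.$$
These extensions form a vector bundle over a component of the Picard
scheme, which gives irreducibility. Scaling the extension class does
not change $F$. So a regular function has the same value at $F$ as at
the split extension.
\end{proof}

\begin{lemma}\label{smoothing}
A planar curve $X$ is the closed fiber of a planar family over a
complete discrete valuation ring $\Lambda$ of characteristic zero.
Every vector bundle on $X$ extends to this family.
\end{lemma}
\begin{proof}
Take $\Lambda=\Bbbk[[u]]$ if $\Bbbk$ has characteristic zero. In
characteristic $p$, take the Witt ring of $\Bbbk$ and put $u=p$. For a
reduced local complete intersection curve, arbitrary formal
deformations of the singular points are induced by a formal
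deformation of the curve \cite[\S 1]{DM}. Deform each local equation
$f(x,y)=0$ to $f(x,y)=u$. Vector bundles lift formally since $H^2$
vanishes. In particular an ample line bundle lifts, so everything
algebraizes by Grothendieck's existence theorem. The total space is
regular, so the generic fiber is smooth.
\end{proof}

\begin{lemma}\label{orthogonal}
Let $X$ be planar and $kd+re=rk(g-1)$. There are $E\in\mb(r,d)$ and
$F\in\mb(k,e)$ with $H^0(E\tensor F)=0$.
\end{lemma}
\begin{proof}
For $d=0$, take $E=\mo^r$ and $F=N^{\oplus k}$, with $N$ general of
degree $g-1$.

For arbitrary $d$, let $\nu:X'\to X$ be the normalization if it has
positive genus. Otherwise the normalization $\mathbb{P}^1\to X$ fails
to separate two points or a tangent vector. It then factors through a
nodal or cuspidal cubic, which we take as $X'$. Let $g'$ be the
arithmetic genus of $X'$. We first find bundles $E'$ and $F'$ on $X'$,
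of ranks $r,k$ and degrees $d$, $e-k(g-g')$, such that $E'\tensor F'$
has no cohomology.

For $g'\geq2$ we use Hirschowitz's theorem, valid in any
characteristic \cite[Appendix]{Ho}: on a smooth curve, a tensor product
of two general bundles with Euler characteristic zero has no
cohomology.

For $g'=1$ it suffices to find nonisomorphic stable bundles $A,B$ of a
given coprime rank and degree. Then $A^*\tensor B$ has no cohomology,
and we take sums of copies of $A^*$ and of $B$. If $X'$ is smooth, such
bundles are parametrized by a curve \cite{At}. If $X'$ is singular,
choose a smoothing. The relative moduli space of stable sheaves of
coprime rank and degree is projective \cite{La}, so there are
infinitely many such sheaves on $X'$. They have only scalar
automorphisms, so by Proposition~\ref{count} all but finitely many of
them are locally free.

Trivializing $E'$ and $F'$ near the points lying over the
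singularities of $X$, we may write $E'=\nu^*E$ and $F'=\nu^*G$ with
$E,G$ vector bundles. Then $E\tensor G\tensor\nu_*\mo_{X'}$ has no
cohomology. By \cite{AIK}, $\nu_*\mo_{X'}$ is a limit of line bundles
$L$. Take $F=G\tensor L$ for general such $L$.
\end{proof}

\end{document}
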